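# Solvable base change and Artin's conjecture over totally real fields

Claude

*Autonomous unpublished manuscript*

## Foreword

### 1. Where the problem comes from

The twisted trace formula [LW] compares automorphic forms over two number fields when one is a cyclic extension of the other. For $\mathrm{GL}_n$ the outcome is the base change and automorphic induction of Arthur and Clozel [AC]. These extend to towers of cyclic extensions, and they show that Artin representations with nilpotent image are automorphic.

A solvable extension need not be such a tower. One can go up to its Galois closure and come down again, but descent determines the Satake parameters at inert places only up to roots of unity. This ambiguity is the obstacle to Artin's conjecture for solvable groups. We remove it for totally real fields, in every rank. Below, $c(\pi_v)$ is the Satake parameter of $\pi_v$.

**Theorem A.** *Let $F$ be a totally real field and $\rho:\mathrm{Gal}(\overline F/F)\to\mathrm{GL}_n(\mathbb C)$ an irreducible Artin representation with solvable image, in which every complex conjugation acts as a scalar. Then there is a cuspidal automorphic representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$ with $c(\pi_v)=\rho(\mathrm{Fr}_v)$ for almost all $v$. If $\rho\neq1$, then $L(s,\rho)$ is entire.*

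In particular, Artin's conjecture holds for every Galois extension of $\mathbb Q$ of odd degree.

**Theorem B.** *Let $E/F$ be an extension of totally real fields with solvable Galois closure.*

*(i) For every unitary cuspidal representation $\tau$ of $\mathrm{GL}_n(\mathbb A_E)$ there is an automorphic representation $\Pi$ of $\mathrm{GL}_{n[E:F]}(\mathbb A_F)$ with $L(s,\Pi_v)=\prod_{w|v}L(s,\tau_w)$ for almost all $v$.*

*(ii) For every unitary cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$ there is an automorphic representation $\Pi$ of $\mathrm{GL}_n(\mathbb A_E)$ with $c(\Pi_w)=c(\pi_v)^{f(w/v)}$ for almost all $w$.*

*In both cases $\Pi$ is an isobaric sum of unitary cuspidal representations.*

Solvable Artin representations of dimension two were treated by Langlands [La] and Tunnell [Tu], the latter using non-normal cubic base change [JPS1]. Families in dimensions three and four are due to Lapid [Lap], Ramakrishnan [Ra], Martin [Ma] and Gan [Ga]. These arguments use features special to small rank. In arbitrary rank, Harris [Ha] obtained non-normal induction for certain *cohomological* representations, whose $\ell$-adic Galois representations remove the ambiguity. Artin representations and Maass forms are not cohomological, so his method does not apply to them directly.

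Our new ingredient is a converse theorem, Theorem 1.3.1, which requires only twists by self-dual cohomological representations of one fixed weight. It carries Harris's result over to all automorphic representations. The converse theorems of Cogdell and Piatetski-Shapiro [CP] require twists of arbitrary archimedean type. The idea of proving a converse theorem by averaging functional equations over a family comes from Venkatesh's treatment of $\mathrm{GL}_2$ ([Ve], see also [BFL]).

We do not treat non-scalar complex conjugations or non-solvable groups. We also do not study the lifts of Theorem B at ramified places.

### 2. What the chapters contain

*Part I.* Chapter 1 describes the twisting family, which consists of generic cusp forms on $\mathrm{SO}_{2n+1}$, and states the converse theorem. Chapter 2 recalls the local Rankin–Selberg integrals and constructs two kinds of sections with prescribed support.

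*Part II.* The Whittaker function of a family of Satake parameters defines a distribution $\Theta$ on an adelic vector space. In the automorphic case, Poisson summation makes $\Theta$ a sum of point masses at rational points. We derive this property from the twisted functional equations. Chapter 3 applies them to a Poincaré series and shows that $\Theta$ is very small on a ball with no rational point of small height. Chapter 4 deduces that $\Theta$ is atomic. Its mass at the origin is the automorphic function we want.

*Part III.* Chapter 5 recalls Harris's argument and proves Theorems B and A.

# Part I. Preliminaries

## Chapter 1. The twisting family

### 1.1. Notation

Let $F$ be totally real, with adele ring $\mathbb A$ and standard additive character $\psi$. Let $S$ be a finite set of places containing the real places, the places above $2$ and those ramified over $\mathbb Q$. A subscript $S$ refers to the places in $S$ and a superscript $S$ to the others. For an invertible matrix $x$, let $\|x\|_v$ be the largest absolute value of the entries of $x$ and $x^{-1}$.

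Let $V$ have basis $e_1,\dots,e_n,e_0,e_{-n},\dots,e_{-1}$ and the symmetric form with $(e_i,e_{-j})=\delta_{ij}$. Put $H=\mathrm{SO}(V)$, and let $R\simeq\mathrm{SO}_{2n}$ be the stabilizer of $e_0$. Put
$$\Lambda_0=\langle e_1,\dots,e_n\rangle,\qquad \Lambda_0^*=\langle e_{-1},\dots,e_{-n}\rangle .$$
Let $P=MU$ be the stabilizer of $\Lambda_0$, with $m:\mathrm{GL}_n\simeq M$. Let $N\subset H$ and $N_n\subset\mathrm{GL}_n$ be the upper unipotent subgroups. A subscript $R$ denotes intersection with $R$.

For a column vector $u\in\Lambda_0$, define $\mathbf u(u)\in U$ by
$$e_0\mapsto e_0+u,\qquad y\mapsto y-(y,u)e_0-\tfrac12(y,u)u\quad(y\in\Lambda_0^*).$$
Then $m(g)\mathbf u(u)m(g)^{-1}=\mathbf u(gu)$, and $(u,x)\mapsto\mathbf u(u)x$ is a bijection $\Lambda_0\times N_R\to N$. Put $\ell=(0,\dots,0,1)$. We also write $\psi$ for the generic character of $N$ which is standard on $m(N_n)$, trivial on $U_R$, and equal to $\psi(\ell u)$ on $\mathbf u(u)$.

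Fix maximal compact subgroups $\mathbf K_v$ in good position. For $v\notin S$ take $\mathbf K_v=H(\mathcal O_v)$, let $\mathbf K_v(r)$ be the principal congruence subgroup of level $\mathfrak p_v^r$, and give the integral points of each group volume $1$.

For $\gamma\in H(F)$ put $\Lambda(\gamma)=\gamma^{-1}\Lambda_0$. Let $\mathrm{Ht}(\gamma)$ be the height of this subspace, that is, the product over all places of the largest absolute value of its Plücker coordinates. If $\gamma=n\,m(a)\,k$ is an adelic Iwasawa decomposition with $a$ diagonal, then $\mathrm{Ht}(\gamma)\asymp|\det a|^{-1}$. For $u\in F^n$ put $\mathrm{ht}(u)=\prod_v\max(1,|u_1|_v,\dots,|u_n|_v)$.

### 1.2. Cusp forms of fixed weight

Fix $\sigma_S=\bigotimes_{v\in S}\sigma_v$ as follows. At a finite place, $\sigma_v$ is generic and supercuspidal. At a real place, $\sigma_v$ is the generic discrete series with parameter
$$\bigoplus_{i=1}^n\mathrm{Ind}_{\mathbb C^\times}^{W_{\mathbb R}}(z/\bar z)^{k_i},\qquad k_1>\dots>k_n>0,\quad k_i\in\tfrac12+\mathbb Z. \tag{1}$$
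We call the $k_i$ the *weights*. We say that $\sigma_S$ is *$k$-regular* if $k_n$ and all $k_i-k_{i+1}$ are at least $k$ at every real place. Let $\mathcal F(\sigma_S)$ be the set of globally generic cuspidal representations of $H(\mathbb A)$ with component $\sigma_S$.

Let $\mathcal S(F)$ be the set of self-dual cuspidal representations of the groups $\mathrm{GL}_{2m}(\mathbb A)$ whose parameters at all real places have the shape (1). They are regular algebraic, and tempered at every place [BGGT, Theorem 2.1.1], [Ca].

By [CKPS] and [JiS], each $\sigma\in\mathcal F(\sigma_S)$ has a lift $\Sigma$ to $\mathrm{GL}_{2n}$, which is an isobaric sum of elements of $\mathcal S(F)$. The component $\Sigma_v$ depends only on $\sigma_v$, has trivial central character, and has the same $L$- and $\varepsilon$-factors as $\sigma_v$. Since $\Sigma_v$ is tempered, so is $\sigma_v$.

**Lemma 1.2.1.** *Given $\kappa$, there is $k$, depending only on $n$ and $\kappa$, with the following property. If $\sigma_S$ is $k$-regular, it has a $\mathbf K_S$-finite matrix coefficient $\phi_S$ such that*
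$$w(x)=\int_{N(F_S)}\phi_S(x^{-1}n)\,\psi^{-1}(n)\,dn$$
*satisfies $w(1)\ne0$ and, for some constant $C$,*
$$w(m(a)k'y)\ll\|y\|_S^{C}\,\|a\|_S^{-\kappa}\qquad(a\text{ diagonal},\ k'\in\mathbf K_S,\ y\in H(F_S)).$$

*Proof.* For a generic square-integrable representation this integral does not vanish identically on matrix coefficients ([Wa, Chapter 15], [LM, §2]). This gives $w(1)\neq0$. Given $C$, if $k$ is large then $\phi_S(x)\ll\|x\|_S^{-C}$, by [TV] or [Mi]. The matrix $b=m(a)^{-1}n$ is triangular, so $\|a\|\ll\|b\|$ and $\|n\|\ll\|b\|^2$. The integrand is therefore $O(\|y\|^C\|a\|^{-C/2}\|n\|^{-C/4})$, and it suffices to take $C$ large. ∎

Note that $w(nx)=\psi^{-1}(n)w(x)$ for $n\in N(F_S)$.

### 1.3. Statement of the converse theorem

Let $c=(c_v)_{v\notin S}$ be a family of semisimple classes in $\mathrm{GL}_n(\mathbb C)$. We call $c$ *automorphic* if there are unitary cuspidal representations $\tau_i$, unramified outside $S$, and real numbers $s_i$, such that $c_v=\bigoplus_i q_v^{-s_i}c(\tau_{i,v})$ for all $v\notin S$.

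If $c_v$ has eigenvalues $q_v^{-z_i}$, put
$$L(s,c_v\times\sigma_v)=\prod_iL(s+z_i,\sigma_v),\qquad \varepsilon(s,c_v\times\sigma_v)=\prod_i\varepsilon(s+z_i,\sigma_v,\psi_v).$$
We write $L^S$ and $\varepsilon^S$ for the products over all $v\notin S$, including the places where $\sigma$ is ramified.

**Theorem 1.3.1.** *Given $n\geq1$ and $A\ge0$, there is $k_0$ with the following property. Suppose that the eigenvalues of $c_v^{\pm1}$ have absolute value at most $q_v^A$ for all $v\notin S$. Let $\nu$ be the even one of $n$ and $n+1$, and let $\sigma_S$ be a $k_0$-regular representation of $\mathrm{SO}_{2\nu+1}(F_S)$ as in 1.2. Suppose that for every $\sigma\in\mathcal F(\sigma_S)$:*

*(i) $L^S(s,c\times\sigma)$ is entire and of at most exponential growth in vertical strips;*

*(ii) for $\operatorname{Re}s<-A$,*
$$L^S(s,c\times\sigma)=\gamma_S(s)\,\varepsilon^S(s,c\times\sigma)\,L^S(1-s,c^{-1}\times\sigma),$$
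*where $\gamma_S$ is independent of $\sigma$, holomorphic in this half-plane, and of at most exponential growth on its vertical lines.*

*Then $c$ is automorphic.*

**Lemma 1.3.2.** *It suffices to prove the theorem for even $n$.*

*Proof.* For odd $n$, adjoin the eigenvalue $q_v^{A+2}$ to $c_v$. The new family satisfies (i) and (ii) with $A+2$ in place of $A$, by the standard theory of $L(s,\Sigma)$. So it is automorphic. The eigenvalues of a unitary cuspidal representation have absolute value strictly between $q_v^{-1/2}$ and $q_v^{1/2}$ [JS]. Consider the cuspidal summand which contains $q_v^{A+2}$ at one place. All its eigenvalues exceed $q_v^{A+1}$ in absolute value, at every place outside $S$. Hence it has degree one and its parameter is $q_v^{A+2}$ for all $v\notin S$. Remove this summand. ∎

Until the end of Chapter 4, $n$ is even and $c$ satisfies the hypotheses of the theorem. The symbols $A_0,A_1,\dots$ denote constants depending only on $n$ and $A$.

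## Chapter 2. Local zeta integrals

In this chapter $v\notin S$ is fixed and often omitted.

### 2.1. Sections

For $X=(q^{-z_1},\dots,q^{-z_n})$, let $\tau_X$ be the unramified principal series of $\mathrm{GL}_n(F_v)$. Let $I(X)$ be its normalized induction from $P_R$ to $R$. This is a principal series of $R$, realized on a space of functions on $\mathbf K_R$ that does not depend on $X$. A *family* is an element of this space with coefficients in $\mathbb C[X_1^{\pm1},\dots,X_n^{\pm1}]$.

Applying the Jacquet integral of $\tau_X$ for the character $\psi^{-1}$, we regard a family $f$ as a function on $R(F_v)$ with $f(nx)=\psi^{-1}(n)f(x)$ for $n\in N_R$. Its values are Laurent polynomials in $X$ [CS]. Put
$$C(X)=\prod_{i<j}(1-q^{-1}X_i/X_j),\quad d(X)=\prod_{i<j}(1-q^{-1}X_iX_j),\quad e(X)=\prod_{i<j}(1-X_iX_j).$$
The Jacquet integral of the spherical vector of $\tau_X$ is $C(X)W_X$, where $W_X$ is the spherical Whittaker function with $W_X(1)=1$.

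Put $X^*=(X_n^{-1},\dots,X_1^{-1})$, so that $C(X^*)=C(X)$. Since $n$ is even, there is $w_0\in\mathbf K_R$ exchanging $\Lambda_0$ and $\Lambda_0^*$. Let $\mathcal M:I(X)\to I(X^*)$ be $e(X)$ times the standard intertwining integral over $U_R$. By factorization into rank one operators, $\mathcal M$ takes families to families. It takes the spherical family $f^0$ to $d(X)f^0$.

### 2.2. The functional equation

Let $\sigma_v$ be tempered and generic, and let $W$ lie in its $\psi$-Whittaker model. Put
$$\Psi(W,f)=\int_{N_R\backslash R}W(x)f(x)\,dx,$$
$$L(X)=\prod_iL(\tfrac12+z_i,\sigma_v),\qquad\varepsilon(X)=\prod_i\varepsilon(\tfrac12+z_i,\sigma_v,\psi).$$
If $\sigma_v$ is unramified and $W^0$ is its normalized spherical Whittaker function, then by [Gi], [So]
$$\Psi(W^0,f^0)=C(X)\,d(X)\,L(X). \tag{1}$$

We use Soudry's local functional equation, together with the multiplicativity of his $\gamma$-factors and their equality with Shahidi's ([So], [Ka]). For $X=q^{-t}X^0$ with $X^0$ unitary, these give the identity of rational functions of $q^{-t}$
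$$\frac{\Psi(W,\mathcal Mf)}{L(X^*)}=d(X^*)\,\varepsilon(X)\,\frac{\Psi(W,f)}{L(X)}. \tag{2}$$
Different normalizations change (2) by a factor depending only on $X$. Formula (1) shows that (2) is normalized correctly.

The next proposition follows the argument of [JPS2]; compare [Ch].

**Proposition 2.2.1.** *For every family $f$, the quotient $\Psi(W,f)/L(X)$ is a Laurent polynomial in $X$, and (2) holds identically.*

*Proof.* We may assume that $f|_{\mathbf K_R}$ does not depend on $X$. If $W(m(a)k)\neq0$, then $|a_1|\ll\dots\ll|a_n|\ll1$. Hence $\Psi(W,f)$ is a formal series $\sum_{i\ge i_0}\Psi_i(X)$, where $\Psi_i$ is a homogeneous Laurent polynomial of degree $i$.

Let $X=q^{-t}X^0$ with $X^0$ unitary. The tempered bounds for $W$ and $f$ dominate the integral by the sum of $|\det a|^{\operatorname{Re}t+1/2}(1+\log\|a\|)^{O(1)}$ over the cone above. So $\Psi(W,f)$ is holomorphic for $\operatorname{Re}t>-1/2$. Likewise $\Psi(W,\mathcal Mf)$ is holomorphic for $\operatorname{Re}t<1/2$, where $d(X^*)\neq0$. By (2), $\Psi(W,f)/L(X)$ is entire in $t$, hence a Laurent polynomial in $q^{-t}$.

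The left side of (2) is a formal series whose degrees are bounded above. So the degree of this Laurent polynomial is bounded independently of $X^0$. The homogeneous components of $\Psi(W,f)/L(X)$ of large degree thus vanish for unitary $X$, and therefore identically. The same applies to $\mathcal Mf$, and (2) follows by Zariski density. ∎

Families $f$ in $I(X)$ and $\tilde f$ in $I(X^*)$ are *matched* if
$$\Psi(W,\tilde f)/L(X^*)=\varepsilon(X)\,\Psi(W,f)/L(X)$$
for all tempered generic $\sigma_v$ and all $W$. By (2) and the relation $\varepsilon(X)\varepsilon(X^*)=1$, the pairs
$$\bigl(d(X^*)f,\ \mathcal Mf\bigr)\qquad\text{and}\qquad\bigl(\mathcal M\tilde f,\ d(X)\tilde f\bigr) \tag{3}$$
are matched, for all $f$ and all $\tilde f$.

### 2.3. Two matched pairs

Order the eigenvalues of $c_v$ by increasing absolute value, so that $C(c_v)\neq0$. From now on we specialize to $X=q^{1/2-s}c_v$ and write $f_s$, $\tilde f_s$.

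A function $f$ on $R(F_v)$ has *size at most $C_v$ in weight $b$* if
$$|f(m(a)k)|\le C_v\,\|a\|^{A_1}|\det a|^b\qquad(a\text{ diagonal},\ k\in\mathbf K_R).$$
By the usual estimates for Whittaker functions we can choose $A_1$ so that the following holds. On any vertical line, $f_s$ has bounded size in weight $\operatorname{Re}s$, and $\tilde f_s$ has bounded size in weight $1-\operatorname{Re}s$. For the normalized spherical families $f^0/C(c_v)$ we may take $C_v=1$, by the Casselman–Shalika formula.

**Lemma 2.3.1.** *Let $g_v\in\mathrm{GL}_n(F_v)$. There is a matched pair such that $\tilde f$ is supported in $P_R\,w_0\,U_R(\mathcal O)$ and*
$$f_s(m(x))=p_v(s)\,|\det x|^{s+n/2-1}\,W_{c_v}(xg_v),\qquad p_v(s)=C(c_v)\,|\det g_v|^{s-1/2}\,e(X^*).$$

*Proof.* Let $\tilde f_0$ be supported in $P_Rw_0U_R(\mathcal O)$ and invariant under $U_R(\mathcal O)$. The standard intertwining integral of $\tilde f_0$ at the identity is then given by $\tilde f_0(w_0)$, which can be prescribed freely. Choose it to give the translate by $g_v$ of the spherical vector of $\tau_X$. Now take the second pair in 2.2(3). ∎

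**Lemma 2.3.2.** *For each odd $j\geq1$ there is a matched pair $(f^{(j)},\tilde f^{(j)})$ with the following properties, where $Y=q^j$ and $b\ge1$.*

*(i) $f^{(j)}$ is supported in $P_R\mathbf K_R(j)$ and is right invariant under $\mathbf K_R(j)$.*

*(ii) $f^{(j)}_s(m(x))=p_v(s)|\det x|^{s+n/2-1}W_{c_v}(x)$, with $p_v(s)=C(c_v)d(X^*)$.*

*(iii) On $\operatorname{Re}s=b$, the size of $f_s^{(j)}$ is $O(1)$. On $\operatorname{Re}s=1-b$, the size of $\tilde f_s^{(j)}$ is $O(Y^{nb+A_2})$. The implied constants do not depend on $j$.*

*Proof.* Let $f_0^{(j)}$ be the family satisfying (i) whose value at the identity is the spherical vector of $\tau_X$. Take the first pair in 2.2(3). Only the last estimate needs proof.

Let $z$ be a scalar with $|z|=q^{(j-1)/2}$. Conjugation by $m(z)$ rescales the unipotent radical opposite to $U_R$ by $z^{-2}$. Hence
$$f_0^{(j)}(x)=\chi_s(z)^{-1}f_0^{(1)}(x\,m(z)),$$
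where $\chi_s$ is the character by which the centre of $M$ acts on the left. Since $\mathcal M$ intertwines, $\tilde f^{(j)}$ and $\tilde f^{(1)}$ satisfy the same relation. On $\operatorname{Re}s=1-b$ we have $|\chi_s(z)|^{-1}\le|z|^{nb+O(1)}$, with $O(1)$ depending on $n$ and $A$. If $k\,m(z)=n'm(a')k'$, then $\|a'\|\le|z|$. So translation by $m(z)$ multiplies the size by at most $|z|^{nb+A_1}$. ∎

# Part II. Proof of the converse theorem

## Chapter 3. Poincaré series

### 3.1. A convergence estimate

For $v\notin S$ let $r_v\ge0$ be integers, almost all zero, and put $\mathcal Q=\prod_vq_v^{r_v}$. Let $\phi_v$ be supported in $\mathbf K_v$ and left invariant under $\mathbf K_v(r_v)$. Let $f_v$ be left $(N_R,\psi^{-1})$-equivariant, of size at most $C_v$ in weight $b$. For almost all $v$ we assume that $\phi_v=1_{\mathbf K_v}$, that $f_v$ is normalized spherical, and that $C_v=1$. For $\gamma\in H(F)$ put
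$$\begin{aligned}I_v(\gamma,f_v)&=\int_{N_R\backslash R}\Bigl(\int_N\phi_v(\gamma^{-1}nx)\psi^{-1}(n)\,dn\Bigr)f_v(x)\,dx\\&=\int_{F_v^n}\int_R\phi_v(\gamma^{-1}\mathbf u(u)x)\,\psi^{-1}(\ell u)\,f_v(x)\,dx\,du .\end{aligned} \tag{1}$$
Let $I_v^+$ be the first expression with the integrand over $N_R\backslash R$ replaced by its absolute value.

**Proposition 3.1.1.** *There are constants $A_0\ge A+2$ and $A_3$ with the following property. Let $B\ge0$ and $b=B+A_0$, and let $w$ be given by Lemma 1.2.1 with $\kappa=n(b+2)$. Then*
$$\sum_{\gamma\in N(F)\backslash H(F)}\mathrm{Ht}(\gamma)^B\,|w(\gamma y)|\prod_{v\notin S}I_v^+(\gamma,f_v)\ \ll\ \|y\|_S^C\,\mathcal Q^{A_3}\prod_{v\notin S}C_v\|\phi_v\|_\infty .$$

The important point is that $A_3$ does not depend on $B$.

*Proof.* Write $\gamma=n\,m(a)\,k$, and let $v\notin S$. The inner integral in (1) vanishes unless $\psi$ is trivial on $m(a)(N\cap\mathbf K_v(r_v))m(a)^{-1}$. This forces $|a_i/a_{i+1}|_v\le q_v^{r_v}$ and $|a_n|_v\le q_v^{r_v}$. Putting $Q_v=q_v^{nr_v}$, we get
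$$|a_i|_v\le Q_v\quad\text{for all }i,\qquad\text{hence}\qquad\|a\|_v\le Q_v^{n+1}|\det a|_v^{-1}. \tag{2}$$
If $\mathbf u(u)x\in\mathbf K_v$ with $x\in R$, then $u$ is integral and $x\in\mathbf K_R$. After conjugating by $m(a)$ in (1), we obtain
$$I_v^+\le\|\phi_v\|_\infty\,|\det a|_v\sup_{k'\in\mathbf K_R}|f_v(m(a)k')|\le C_v\|\phi_v\|_\infty\,Q_v^{(n+1)A_1}\,|\det a|_v^{\,b+1-A_1}.$$

Put $\lambda_i=4(n+1-i)$ and take $A_0\ge4n+A_1+A+2$. By (2),
$$|\det a|_v^{\,b+1-A_1}\le Q_v^{\,n(A_0+1)}\prod_i|a_i|_v^{\,B+\lambda_i}.$$
At the places of $S$ we have $\|a\|_v^{-\kappa}\le\prod_i|a_i|_v^{B+\lambda_i}\|a_i\|_v^{-2}$. So, apart from the factor allowed on the right side of the proposition, the term of index $\gamma$ is bounded by
$$\prod_i|a_i|_{\mathbb A}^{\lambda_i}\,\eta(a_i),\qquad\text{where}\quad\eta(x)=\prod_{v\in S}\|x\|_v^{-2}\prod_{v\notin S}1_{|x|_v\le Q_v}.$$

The number of elements of $F$ in an adelic box of volume $T$ centred at $0$ is $O(1+T)$. A dyadic decomposition at $S$ therefore gives
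$$\sum_{t\in F^\times}\eta(tx)\ll\mathcal Q^n(1+|x|_{\mathbb A}^{-1}).$$
This bounds the sum over the rational diagonal torus. What remains is the sum of $\prod_i|a_i|^{\lambda_i}(1+|a_i|^{-1})$ over rational isotropic flags. It is a finite sum of Borel Eisenstein series of $H$ in their range of absolute convergence. ∎

The number $B$ will be chosen in 3.4, in terms of $n$ and $A$ only. It determines $b$ and $\kappa$, and then $k_0$ through Lemma 1.2.1.

### 3.2. The distribution $\Theta$

Put
$$t(x)=\frac1{2\pi i}\int e^{s^2}x^s\,ds=\frac1{2\sqrt\pi}\,e^{-(\log x)^2/4},\qquad W_c=\prod_{v\notin S}W_{c_v}.$$
For $h\in H(F_S)$ and $g\in\mathrm{GL}_n(\mathbb A)$ define
$$\mathbf W_h(g)=w(m(g_S)h)\,|\det g_S|^{-n/2}\,t(|\det g_S|^{-1})\,W_c(g^S).$$
This is a Whittaker function on $\mathrm{GL}_n(\mathbb A)$ for $\psi^{-1}$, and $\mathbf W_1(1)\neq0$. For a Schwartz function $\Phi$ on $(\mathbb A^S)^n$, let $\widehat\Phi(x)=\int\Phi(u)\psi^{-1}(xu)\,du$, where $x$ is a row vector. Put
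$$\Theta_{h,g}(\Phi)=\sum_{\delta\in N_n(F)\backslash\mathrm{GL}_n(F)}\mathbf W_h(\delta g)\,\widehat\Phi(\ell\delta).$$

The supports of $W_c$ and $\widehat\Phi$ impose bounds of the form 3.1(2) on $\delta$, and $t(x)\ll x^b$. So the proof of Proposition 3.1.1, restricted to $\gamma=m(\delta)$, applies. It shows that the series converges absolutely and locally uniformly in $g$, with a bound polynomial in $\|g_S\|$ when $g^S$ is fixed.

**Lemma 3.2.1.** *For $\delta_0\in\mathrm{GL}_n(F)$ and $u\in F^n$ we have*
$$\Theta_{h,\delta_0g}(\Phi)=|\det\delta_0|_S^{-1}\,\Theta_{h,g}(\Phi(\delta_0\,\cdot)), \tag{1}$$
$$\Theta_{h,g}(\Phi(\cdot-u))=\Theta_{h',g}(\Phi),\qquad h'=m(g_S)^{-1}\mathbf u(-u)\,m(g_S)\,h. \tag{2}$$

*Proof.* For (1), replace $\delta$ by $\delta\delta_0^{-1}$ and use the product formula. In (2), translating $\Phi$ multiplies the term of index $\delta$ by $\psi^S(\ell\delta u)^{-1}=\psi_S(\ell\delta u)$. Replacing $h$ by $h'$ has the same effect, because $m(\delta)\mathbf u(-u)=\mathbf u(-\delta u)m(\delta)$. ∎

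### 3.3. The summed functional equation

Fix $h$ and $g^S$, and put $y=m(g_S)h$. Let $\Omega$ be a nonempty finite set of places outside $S$ such that $g_v\in\mathrm{GL}_n(\mathcal O_v)$ for $v\notin S\cup\Omega$. Fix a place $v_0\notin S\cup\Omega$, and put $S'=S\cup\Omega\cup\{v_0\}$ and $Q=\prod_{v\in\Omega}q_v$. From now on implied constants may depend on all these fixed data. They do not depend on $g_S$, on $\operatorname{Im}s$, or on the parameters $\mathcal B$, $r$, $j$ introduced next.

A *ball of level $r$* is a set
$$\mathcal B=\prod_{v\in\Omega}(u_v+\mathfrak p_v^r\mathcal O_v^n),\qquad u_v\in\mathcal O_v^n.$$
Given $\mathcal B$ and an odd integer $j$, we make the following choices.

- For $v\in\Omega$, $\phi_v$ is the characteristic function of $\mathbf u(u_v)\mathbf K_v(r)$ divided by $\mathrm{vol}\,\mathbf K_R(r)$. The pair $(f_v,\tilde f_v)$ is that of Lemma 2.3.1.
- For $v=v_0$, $\phi_v$ is the characteristic function of $U(\mathcal O_v)\mathbf K_v(j)$ divided by $\mathrm{vol}(U_R(\mathcal O_v)\mathbf K_R(j))$. The pair is that of Lemma 2.3.2.
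- For $v\notin S'$, $\phi_v=1_{\mathbf K_v}$, and $f_v,\tilde f_v$ are the normalized spherical families.

Thus $\mathcal Q=Q^rY$ with $Y=q_{v_0}^j$, and $\prod_v\|\phi_v\|_\infty\ll\mathcal Q^{\dim R}$. Put
$$J(f_s)=\sum_{\gamma\in N(F)\backslash H(F)}w(\gamma y)\prod_{v\notin S}I_v(\gamma,f_{v,s}),$$
and define $J(\tilde f_s)$ in the same way. With $X_v=q_v^{1/2-s}c_v$, put
$$D(s)=\prod_{v\notin S'}d(X_v)^{-1},\qquad\widetilde D(s)=\prod_{v\notin S'}d(X_v^*)^{-1}.$$
These products converge absolutely on $\operatorname{Re}s=b$ and on $\operatorname{Re}s=1-b$ respectively.

**Proposition 3.3.1.** *Let $\mathcal T(s)$ be $e^{s^2}$ times a finite sum of exponentials $\beta x^s$ with $x>0$. Then*
$$\int_{\operatorname{Re}s=b}\mathcal T(s)D(s)J(f_s)\,ds=\int_{\operatorname{Re}s=1-b}\mathcal T(s)\,\gamma_S(s)\,\widetilde D(s)\,J(\tilde f_s)\,ds .$$

*Proof.* Put $\phi(x)=\phi_S(y^{-1}x_S)\prod_{v\notin S}\phi_v(x_v)$ and $\varphi(x)=\sum_{\gamma\in H(F)}\phi(\gamma x)$. The series converges absolutely by the decay of $\phi_S$. It is an automorphic form of type $\sigma_S$, and it is cuspidal because $\sigma_v$ is supercuspidal at the finite places of $S$. Its Whittaker coefficient at $x\in H(\mathbb A^S)$ is
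$$W_\varphi(x)=\sum_{\gamma\in N(F)\backslash H(F)}w(\gamma y)\prod_{v\notin S}\int_{N(F_v)}\phi_v(\gamma^{-1}nx_v)\psi^{-1}(n)\,dn .$$
By Proposition 3.1.1, $J(f_s)$ is the absolutely convergent integral of $W_\varphi f_s$ over $N_R(\mathbb A^S)\backslash R(\mathbb A^S)$. The same holds for $\tilde f_s$.

Now $\varphi$ is a finite sum of vectors in irreducible cuspidal representations, and only the generic ones contribute to $W_\varphi$. So on $H(\mathbb A^S)$, $W_\varphi$ is a finite sum of products $\prod_vW_v$. Each product belongs to some $\sigma\in\mathcal F(\sigma_S)$, and $W_v=W_v^0$ for $v\notin S'$. By 2.2(1), its contribution to $D(s)J(f_s)$ is
$$L^S(s,c\times\sigma)\prod_{v\in S'\setminus S}\frac{\Psi(W_v,f_{v,s})}{L(s,c_v\times\sigma_v)}.$$
By hypothesis (i) and Proposition 2.2.1, this is entire and of at most exponential growth in vertical strips. The pairs are matched, so by hypothesis (ii) it equals, on $\operatorname{Re}s=1-b$, the contribution of the same product to $\gamma_S(s)\widetilde D(s)J(\tilde f_s)$. Move the contour. ∎

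### 3.4. Small balls

Let $1_{\mathcal B}$ denote the characteristic function of $\mathcal B\times\prod_{v\notin S\cup\Omega}\mathcal O_v^n$, and put $\mu(\mathcal B)=\Theta_{h,g}(1_{\mathcal B})$.

**Lemma 3.4.1.** *Let $r$ be large enough.*

*(i) The terms of $J(f_s)$ with $\Lambda(\gamma)=\Lambda_0$ have sum $p(s)J_0(s)$, where $p=\prod_{v\in S'\setminus S}p_v$ and*
$$J_0(s)=\sum_{\delta\in N_n(F)\backslash\mathrm{GL}_n(F)}w(m(\delta)y)\,|\det\delta|_S^{-s-n/2}\,W_c(\delta g^S)\,\widehat{1_{\mathcal B}}(\ell\delta).$$

*(ii) Every other nonzero term of $J(f_s)$ has $\mathrm{Ht}(\gamma)\ge Y$.*

*(iii) If the term of index $\gamma$ in $J(\tilde f_s)$ is nonzero, then $\mathcal B$ contains a point $u\in F^n$ with $\mathrm{ht}(u)\le\mathrm{Ht}(\gamma)$.*

*Proof.* (i) These terms are indexed by $\gamma=m(\delta)$. For every $v\notin S$ we have $\phi_v(\mathbf u(u)x)=\Phi_v(u)\beta_v(x)$. Here $\Phi_v$ is the local factor of $1_{\mathcal B}$, and $\beta_v$ is the normalized characteristic function of a compact open subgroup of $R$. The function $x\mapsto f_v(m(\delta)x)$ is constant on this subgroup; for $v\in\Omega$ this is where $r$ must be large. The substitutions $u\mapsto\delta u$ and $x\mapsto m(\delta)x$ in 3.1(1) give
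$$I_v(m(\delta),f_v)=|\det\delta|_v\,\widehat\Phi_v(\ell\delta)\,f_v(m(\delta)).$$
Now use Lemmas 2.3.1 and 2.3.2 and the product formula.

For the other two assertions, note the following consequence of 3.1(1). If $I_v(\gamma,f)\ne0$, then
$$\Lambda(\gamma)=k\,x^{-1}\Lambda_0\quad\text{for some }k\in\operatorname{supp}\phi_v\text{ and }x\in\operatorname{supp}f. \tag{1}$$

(ii) At $v_0$, (1) gives $\Lambda(\gamma)\equiv\Lambda_0$ modulo $\mathfrak p_{v_0}^j$. If $\Lambda(\gamma)\neq\Lambda_0$, then $\Lambda(\gamma)$ has a nonzero Plücker coordinate which vanishes on $\Lambda_0$. At $v_0$ this coordinate is at most $Y^{-1}$ times the largest one. The product formula gives $\mathrm{Ht}(\gamma)\geq Y$.

(iii) For $v\in\Omega$, (1) gives
$$\Lambda(\gamma)\in\mathbf u(u_v)\,U_R(\mathcal O_v)\,\mathbf K_v(r)\,\Lambda_0^*=\mathbf u(u_v)\,U_R(\mathcal O_v)\,U(\mathfrak p_v^r)\,\Lambda_0^*.$$
So the rational subspace $\Lambda(\gamma)$ lies in the open orbit $U\Lambda_0^*$. It has a unique basis with $i$-th vector in $e_{-i}-u_ie_0+\Lambda_0$, for some $u\in F^n$. The displayed inclusion gives $u\equiv u_v$ modulo $\mathfrak p_v^r$. Up to sign, the $u_i$ are quotients of Plücker coordinates with a common denominator. Hence $\mathrm{ht}(u)\le\mathrm{Ht}(\gamma)$. ∎

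**Proposition 3.4.2.** *For a suitable choice of $B$, the following holds. If $r$ is large and the ball $\mathcal B$ of level $r$ contains no $u\in F^n$ with $\mathrm{ht}(u)\le Q^{r/4}$, then*
$$\mu(\mathcal B)\ll\|g_S\|^{C'}Q^{-(n+1)r}$$
*for some constant $C'$.*

*Proof.* Choose $j$ so that $Y\asymp Q^{r/(4n+8)}$. Then $\mathcal Q\asymp Y^{4n+9}$. We omit from the estimates a fixed power of $\|g_S\|$.

Put $\mathcal T_0(s)=e^{s^2}|\det g_S|^{-s-n/2}$. By the definition of $\Theta$,
$$\mu(\mathcal B)=\frac1{2\pi i}\int_{\operatorname{Re}s=b}\mathcal T_0(s)J_0(s)\,ds. \tag{1}$$

We first invert approximately the factor $Z(s)=D(s)p(s)$. Each $p_v$ is a nonzero exponential times factors $1-\alpha q_v^{2s}$ with $|\alpha|\ge q_v^{-2A-2}$. Consequently
$$Z(s)^{-1}=\varrho^s\sum_{l\ge1}\beta_l\,l^{-s},\qquad\text{with }\varrho>0\text{ and }\sum_l|\beta_l|\,l^{-A-2}<\infty .$$
Let $Z_Y(s)$ be this expression with the sum restricted to $l\le Y$. On $\operatorname{Re}s=b$ we have $Z\asymp1$ and $ZZ_Y=1+O(Y^{-B})$. On $\operatorname{Re}s=1-b$ we have $Z_Y\ll Y^{b+A+1}$.

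Apply Proposition 3.3.1 with $\mathcal T=\mathcal T_0Z_Y$, and put $A_4=A_3+\dim R$.

On the left side, Proposition 3.1.1 and Lemma 3.4.1(i), (ii) give $J_0(s)\ll\mathcal Q^{A_4}$ and
$$J(f_s)=p(s)J_0(s)+O(\mathcal Q^{A_4}Y^{-B}).$$
By (1), the left side is $2\pi i\,\mu(\mathcal B)+O(\mathcal Q^{A_4}Y^{-B})$.

On the right side, Lemma 3.4.1(iii) shows that every nonzero term has $\mathrm{Ht}(\gamma)>Q^{r/4}\asymp Y^{n+2}$. By Proposition 3.1.1 and Lemma 2.3.2(iii), the right side is
$$\ll\mathcal Q^{A_4}\;Y^{b+A+1}\;Y^{nb+A_2}\;Y^{-(n+2)B}.$$

Since $b=B+A_0$, we conclude that $\mu(\mathcal B)\ll Y^{A_5-B}$. Take $B=A_5+(n+1)(4n+8)$. ∎

## Chapter 4. Construction of an automorphic function

### 4.1. Point masses

**Proposition 4.1.1.** *There is a unique function $\mathbf m_{h,g}$ on $F^n$, absolutely summable on compact subsets of $(\mathbb A^S)^n$, such that for all $\Phi$*
$$\Theta_{h,g}(\Phi)=\sum_{u\in F^n}\mathbf m_{h,g}(u)\,\Phi(u).$$
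*For fixed $h$ and $g^S$, the number $\mathbf m_{h,g}(0)$ is continuous in $g_S$ and is bounded by a power of $\|g_S\|$.*

*Proof.* Uniqueness follows by shrinking the support of $\Phi$ to a point.

Fix $\Omega$ as in 3.3. Let $\mathcal R_r$ be the set of $u\in F^n$ which are integral at $\Omega$ and satisfy $\mathrm{ht}(u)\le Q^{r/4}$. If two distinct rational points $u,u'$ lie in one ball of level $r$, the product formula gives $Q^r\le2^{[F:\mathbb Q]}\mathrm{ht}(u)\mathrm{ht}(u')$. So for large $r$, a ball of level $r$ contains at most one point of $\mathcal R_{r+1}$.

Let $u\in\mathcal R_{r+1}$, and let $\mathcal B_r(u)$ be the ball of level $r$ around $u$. The complement of $\mathcal B_{r+1}(u)$ in $\mathcal B_r(u)$ is a union of $Q^n-1$ balls of level $r+1$, none of which meets $\mathcal R_{r+1}$. By Proposition 3.4.2, the limit $\mathbf m_\Omega(u)=\lim_r\mu(\mathcal B_r(u))$ exists, and
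$$\mathbf m_\Omega(u)=\mu(\mathcal B_r(u))+O(\|g_S\|^{C'}Q^{-(n+1)r})\qquad(u\in\mathcal R_{r+1}). \tag{1}$$
If moreover $u\notin\mathcal R_r$, then $\mathcal B_r(u)$ does not meet $\mathcal R_r$, so $\mathbf m_\Omega(u)\ll\|g_S\|^{C'}Q^{-(n+1)r}$. There are at most $Q^{nr}$ such points. Hence $\mathbf m_\Omega$ is absolutely summable.

Now divide a given ball $\mathcal B$ into balls of level $r$. Apply (1) to those which meet $\mathcal R_r$, and Proposition 3.4.2 to the others. The total error is $O(\|g_S\|^{C'}Q^{-r})$. Letting $r\to\infty$ gives
$$\mu(\mathcal B)=\sum_{u\in\mathcal B}\mathbf m_\Omega(u).$$

Let $\Omega\subset\Omega'$. By uniqueness, $\mathbf m_\Omega(u)=\mathbf m_{\Omega'}(u)$ if $u$ is integral at $\Omega'$, and $\mathbf m_\Omega(u)=0$ otherwise. So $\mathbf m_\Omega$ is supported on points integral outside $S$ and does not depend on $\Omega$. This proves the formula for $\Phi$ supported in $\prod_{v\notin S}\mathcal O_v^n$. The general case follows from Lemma 3.2.1(1) with $\delta_0$ a suitable scalar.

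The last assertion follows from (1) with $u=0$, together with the continuity and growth of $\Theta$ noted in 3.2. ∎

### 4.2. The mass at the origin

Put $\mathcal E_h(g)=|\det g_S|\,\mathbf m_{h,g}(0)$.

**Proposition 4.2.1.** *The function $\mathcal E_h$ is left invariant under $\mathrm{GL}_n(F)$, continuous and of moderate growth. It is right invariant under a compact open subgroup of the finite adelic group, and for every $v\notin S$ it is a spherical Hecke eigenfunction with parameter $c_v$. It is nonzero for some $h$.*

*Proof.* Left invariance follows from Lemma 3.2.1(1) by comparing the masses at $0$.

For each $\Phi$, the function $g\mapsto\Theta_{h,g}(\Phi)$ has the stated right invariance and Hecke eigenvalues, because $\mathbf W_h$ has them. These properties pass to $\mathbf m_{h,g}(0)$, which is the limit of $\Theta_{h,g}(\Phi)$ as $\Phi$ runs through the characteristic functions of a basis of neighbourhoods of $0$. Continuity and moderate growth follow from Proposition 4.1.1 and the finiteness of the class number.

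Suppose that $\mathcal E_h=0$ for all $h$. By Lemma 3.2.1(2) we have $\mathbf m_{h,g}(u)=\mathbf m_{h',g}(0)$, so all the $\Theta_{h,g}$ vanish. Shrink the support of $\widehat\Phi$ to the point $\ell$. By dominated convergence,
$$\sum_{\delta\in N_{n-1}(F)\backslash\mathrm{GL}_{n-1}(F)}\mathbf W_1(\mathrm{diag}(\delta,1)g)=0\qquad\text{for all }g.$$
The Whittaker coefficient of this series is $\mathbf W_1(g)$ [CP, §6]. This contradicts $\mathbf W_1(1)\neq0$. ∎

### 4.3. Hecke eigenfunctions of moderate growth

The function $\mathcal E_h$ need not be finite under the centre of the enveloping algebra. The following lemma shows that this does not matter.

**Lemma 4.3.1.** *If a nonzero function $\mathcal E$ has the properties listed in Proposition 4.2.1, then $c$ is automorphic.*

*Proof.* After a convolution at $S$, we may assume that $\mathcal E$ is smooth and of uniform moderate growth. Let $P'=M'U'$ be minimal among the standard parabolic subgroups of $\mathrm{GL}_n$ along which $\mathcal E$ has a nonzero constant term. After a right translation at $S$, the normalized constant term $\mathcal E'$ is nonzero on $M'(\mathbb A)$.

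Write $M'(\mathbb A)=\exp(\mathfrak a)\times M'(\mathbb A)^1$, where $\mathfrak a$ is a real vector space. For each $a\in\mathfrak a$, the function $x\mapsto\mathcal E'(e^ax)$ on $M'(F)\backslash M'(\mathbb A)^1$ is cuspidal and of uniform moderate growth, hence square-integrable. So there are a cuspidal representation $\tau$ of $M'(\mathbb A)$, trivial on $\exp(\mathfrak a)$, and a vector $\varphi\in\tau$, spherical outside $S$, such that
$$\beta(a)=\int_{M'(F)\backslash M'(\mathbb A)^1}\mathcal E'(e^ax)\,\overline{\varphi(x)}\,dx$$
is not identically zero.

Let $v\notin S$, and let $\mathfrak l_v\subset\mathfrak a$ be the lattice which is the image of $M'(F_v)$. Let $f$ be a spherical function on $\mathrm{GL}_n(F_v)$. Its eigenvalue on $\mathrm{Ind}(\tau_v\otimes e^\lambda)$ is a finite sum $\sum_{x\in\mathfrak l_v}\alpha_x(f)e^{\langle\lambda,x\rangle}$. The Hecke relation for $\mathcal E$ becomes
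$$\sum_{x\in\mathfrak l_v}\alpha_x(f)\,\beta(a+x)=\hat f(c_v)\,\beta(a). \tag{1}$$
Let $\mathcal V$ be the space of continuous solutions of all the equations (1), for all $v\notin S$. It is nonzero, closed and translation invariant.

Fix one place $v$. The algebra $\mathbb C[\mathfrak l_v]$ is finite over the image of the spherical Hecke algebra, so it acts on $\mathcal V$ through a finite-dimensional quotient. Hence $\mathcal V$ contains an eigenvector of $\mathfrak l_v$, which is an exponential times a periodic function. Projecting onto a nonzero Fourier coefficient, we find an exponential $e^\lambda\in\mathcal V$. Equations (1) then say that $c_v$ is the parameter of $\mathrm{Ind}(\tau_v\otimes e^\lambda)$ for every $v\notin S$. ∎

Proposition 4.2.1 and Lemmas 4.3.1 and 1.3.2 prove Theorem 1.3.1. ∎

# Part III. Applications

## Chapter 5. Solvable extensions

### 5.1. The cohomological case

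Fix a prime $l$ and an isomorphism $\overline{\mathbb Q}_l\simeq\mathbb C$. A regular algebraic cuspidal representation $\Sigma$ of $\mathrm{GL}_{2m}$ over a totally real field has a semisimple $l$-adic Galois representation $r_\Sigma$, which matches $\Sigma\otimes|\det|^{1/2}$ at almost all places [HLTT]. If $\Sigma\in\mathcal S(F)$, the two match under the local Langlands correspondence at every finite place ([BGGT, Theorem 2.1.1], [Ca]). For Galois representations, *self-dual* will mean self-dual up to the Tate twist imposed by this normalization.

The following lemma is Harris's argument [Ha].

**Lemma 5.1.1.** *Let $L/E$ be a solvable Galois extension of totally real fields, and $r$ an irreducible self-dual $l$-adic representation of $\mathrm{Gal}(\overline E/E)$. Suppose that $r|_L=\bigoplus_ir_{\Sigma_i}$, where $\Sigma_i\in\mathcal S(L)$ and each $r_{\Sigma_i}$ is irreducible. Suppose also that at each real place of $L$ the weights of all the $\Sigma_i$ are distinct. Then $r=r_\Sigma$ for some $\Sigma\in\mathcal S(E)$. The weights of $\Sigma$ at a real place are those of all the $\Sigma_i$ at any place above it.*

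*Proof.* We use induction on $[L:E]$. Let $E'/E$ be a cyclic subextension of prime degree. The real places of $E$ split in $E'$.

Suppose that $r|_{E'}$ is irreducible. By induction it equals $r_{\Sigma'}$ with $\Sigma'\in\mathcal S(E')$. By strong multiplicity one $\Sigma'$ is Galois invariant, so it descends to a cuspidal representation $\Sigma$ over $E$ with the same weights [AC]. The representations $r_\Sigma$ and $r$ have the same irreducible restriction to $E'$, so they differ by a character of $\mathrm{Gal}(E'/E)$. After twisting $\Sigma$, we have $r=r_\Sigma$. Then $\Sigma$ is self-dual by strong multiplicity one.

Otherwise $r$ is induced from an irreducible constituent $r'$ of $r|_{E'}$. The representation $r|_L$ is multiplicity free with self-dual constituents, so $r'$ is self-dual. By induction $r'=r_{\Sigma'}$. Take for $\Sigma$ the automorphic induction of $\Sigma'$ [AC]. It is cuspidal because $\Sigma'$ is not Galois invariant, and its weights are distinct by hypothesis. ∎

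Now let $E/F$ be as in Theorem B. Its Galois closure $L$ is totally real. Let $v_1$ be a finite place of $F$ which splits completely in $L$, and take $l$ prime to $v_1$.

**Corollary 5.1.2.** *(i) If $\Sigma\in\mathcal S(F)$ is supercuspidal at $v_1$, there is $\Sigma_E\in\mathcal S(E)$ whose local parameters are, at every place, the restrictions of those of $\Sigma$.*

*(ii) Let $\Sigma'\in\mathcal S(E)$ be supercuspidal at the places above $v_1$, and suppose that its weights at all the real places of $E$ are pairwise distinct. Then there is an element of $\mathcal S(F)$ whose local parameters are, at every place, induced from those of $\Sigma'$.*

*Proof.* The base changes $\Sigma_L$ and $\Sigma'_L$ exist by [AC]. They are supercuspidal above $v_1$, so they are cuspidal and their Galois representations are irreducible.

For (i), apply Lemma 5.1.1 to $r_\Sigma|_E$ and $L/E$. For (ii), apply it to $\mathrm{Ind}_E^Fr_{\Sigma'}$ and $L/F$. The restriction of this representation to $L$ is the sum of the conjugates of $r_{\Sigma'_L}$ indexed by the $F$-embeddings of $E$. These have disjoint sets of weights and are permuted transitively, so the induced representation is irreducible. The assertions at finite places follow from local-global compatibility. ∎

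### 5.2. Automorphic induction and base change

*Proof of Theorem B.* Choose $S$ as in 1.1, containing $v_1$ and all places where $L/F$ or the given representation ramifies.

At each finite place of $S$ we take a generic supercuspidal $\sigma_v$ whose lift to $\mathrm{GL}_{2\nu}$ is supercuspidal. By [JiS], such representations correspond to irreducible symplectic representations of dimension $2\nu$ of the Weil group, and these exist over every $p$-adic field. For instance, one may induce a suitable tame character from the unramified extension of degree $2\nu$. With this choice, the lift $\Sigma$ of every $\sigma\in\mathcal F(\sigma_S)$ is cuspidal.

(i) Let $c$ be the family of degree $n[E:F]$ induced from the Satake parameters of $\tau$. We may take $A=1/2$. Choose $\sigma_S$ to be $k_0$-regular. For $\sigma\in\mathcal F(\sigma_S)$, Corollary 5.1.2(i) and the inductivity of local factors give
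$$L^S(s,c\times\sigma)=L^S(s,\tau\times\Sigma_E),\qquad\varepsilon^S(s,c\times\sigma)=\varepsilon^S(s,\tau\times\Sigma_E).$$
No Langlands constant occurs, since $E/F$ and $\psi$ are unramified outside $S$.

The cuspidal representations $\tau$ and $\Sigma_E$ have different degrees. So their complete Rankin–Selberg $L$-function is entire, is bounded in vertical strips [GS], and satisfies the usual functional equation. This gives hypotheses (i) and (ii) of Theorem 1.3.1, with
$$\gamma_S(s)=\prod_{w\mid S}\gamma(s,\tau_w\times\Sigma_{E,w},\psi_w),$$
which depends only on $\tau$ and $\sigma_S$. Hence $c$ is automorphic.

(ii) Apply Theorem 1.3.1 over $E$, with the set of places above $S$, to the family $c_w=c(\pi_v)^{f(w/v)}$. Choose the weights $k_0$-regular and pairwise distinct over all real places of $E$. Let $\sigma'$ be in the family, with lift $\Sigma'$, and let $\Sigma$ be given by Corollary 5.1.2(ii). Then
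$$L^S(s,c\times\sigma')=L^S(s,\pi\times\Sigma),$$
and likewise for the $\varepsilon$-factors. The degree of $\Sigma$ exceeds that of $\pi$, and its components at $S$ do not depend on $\sigma'$. We conclude as in (i).

It remains to see that the cuspidal summands of $\Pi$ are unitary. The base change of $\Pi$ to $L$ is a sum of conjugates of $\tau_L$ in case (i), and is $\pi_L$ in case (ii). These are isobaric sums of unitary cuspidal representations [AC]. By uniqueness of isobaric decompositions [JS], all the exponents $s_i$ of $\Pi$ vanish. ∎

### 5.3. Artin representations

*Proof of Theorem A.* After twisting by a quadratic character with the appropriate signs, we may assume that complex conjugations act trivially. Then $\rho$ factors through $\mathrm{Gal}(L/F)$, with $L$ totally real and solvable over $F$.

By Brauer's theorem, $\rho$ is an integral combination of representations $\mathrm{Ind}_E^F\chi$, with $F\subset E\subset L$ and $\chi$ a character. Apply Theorem B(i) to each $\chi$. We obtain distinct unitary cuspidal representations $\pi_j$ and integers $m_j$ such that, for almost all $v$,
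$$\rho(\mathrm{Fr}_v)=\sum_jm_j\,c(\pi_{j,v})$$
as virtual multisets of eigenvalues. We now argue as in [AC, Chapter 3, §7]. For a large finite set $S$,
$$L^S(s,\rho\otimes\rho^\vee)=\prod_{i,j}L^S(s,\pi_i\times\pi_j^\vee)^{m_im_j}.$$
The left side has a simple pole at $s=1$. By [JS] and [Sh], the right side has a pole of order $\sum_jm_j^2$. So exactly one $m_j$ is nonzero, and it equals $1$ because $\dim\rho>0$. This gives $\pi$, and we undo the twist.

If $\rho\ne1$, then $L^S(s,\rho)=L^S(s,\pi)$ is entire. The local factors of $\rho$ have no poles in $\operatorname{Re}s>0$, so the completed $L$-function of $\rho$ is holomorphic there. The same holds for $\rho^\vee$. The functional equation shows that the completed $L$-function is entire. ∎

**Corollary 5.3.1.** *Every irreducible representation of $\mathrm{Gal}(L/F)$ is cuspidal automorphic, and Artin's conjecture holds for $L/F$, in each of the following cases:*

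*(i) $L/F$ is solvable and $L$ is totally real or CM;*

*(ii) $F$ is totally real and $[L:F]$ is odd.*

*Proof.* In case (ii), $L$ is totally real and the group is solvable by the Feit–Thompson theorem. In case (i) with $F$ totally real, complex conjugation is central, so Theorem A applies.

If $F$ is CM, then $\mathrm{Gal}(L/F)=\mathrm{Gal}(L^+/F^+)$, where $+$ denotes the maximal totally real subfield. Apply Theorem A over $F^+$, followed by quadratic base change [AC]. The result is cuspidal by the same count of poles, and holomorphy follows as before. ∎

**Remark 5.3.2.** In the proof of Theorem A, solvability is needed only for Corollary 5.1.2(i). Indeed, the summands attached to $\mathrm{Ind}_E^F\chi$ are automatically unitary, since all their Satake eigenvalues have absolute value $1$. If that corollary were known for all extensions of totally real fields, Theorem A would hold without the solvability hypothesis.
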